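\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Spectrum of the periodic KPZ equation]
{The spectrum of the periodic KPZ equation and the Bethe ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectrum of the Markov generator of the KPZ equation on a circle of arbitrary length $L$.
The eigenvalues correspond, with multiplicities, to the pairs of entire functions solving
a Wronskian equation, which is the Bethe equation of the periodic delta Bose gas
with the number of particles continued to zero.
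Every solution gives an eigenvalue, and no eigenvalue is missed.
As an application we construct infinitely many real eigenvalues for every $L$.
The first of them is asymptotic to an explicit constant times $L^{-3/2}$ as $L\to\infty$.
\end{abstract}
\maketitle

{\small
\noindent{\it 2020 Math. Subj. Class.}
60H15, 82B23, 82C22}
\medskip

\section{Introduction}

The subject of this paper is the eigenvalue problem for the Kardar-Parisi-Zhang (KPZ) equation
on a circle of length $L$.
Its Cole-Hopf solution is $\log Z$, where
\begin{align}\label{eq:she}
\partial_{t}Z=\tfrac12\partial_{x}^{2}Z+Z\dot{W}\qquad (x\in\mathbb{R}/L\mathbb{Z})
\end{align}
and $\dot W$ is space-time white noise.
The height modulo constants is a Markov process which preserves the law of the Brownian bridge.
We denote its generator by $\mathcal{L}$.

The $k$-th moment of $Z$ evolves by the Hamiltonian of the attractive periodic delta Bose gas
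with $k$ particles, to which the Bethe ansatz of Lieb and Liniger \cite{LL} applies.
Takeyama \cite{T} constructed Bethe wave functions for a discrete periodic Hamiltonian,
a special case of which governs the moments of the O'Connell-Yor polymer.
Such wave functions describe functionals of $Z$ which are homogeneous polynomials of degree $k$.
The operator $\mathcal{L}$ acts on functionals of degree zero, and among these only the constants are polynomials.
Hence the relaxation of the interface is not described by any finite number of particles.

In the physics literature this difficulty is treated in two ways.
Brunet and Derrida \cite{BD} continued the ground state energy to non-integer $k$.
Gwa and Spohn \cite{GS}, Kim \cite{K} and Prolhac \cite{P1} followed particular solutions of the Bethe equations
of the asymmetric simple exclusion process (ASEP) as the size of the ring tends to infinity.
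The work closest to ours is \cite{P2}, where Prolhac expanded the gap of the weakly asymmetric process
in the asymmetry by solving, order by order, a functional equation of the type \eqref{eq:W} below.
These computations are not rigorous.
On the rigorous side, Gubinelli and Perkowski \cite{GP} constructed a domain for $\mathcal{L}$
and proved exponential ergodicity.
Exact formulas are known for the totally asymmetric process and the periodic KPZ fixed point \cite{BL, BLL},
and the periodic ASEP converges to the latter \cite{ACS}.
As pointed out in \cite{ACS}, the Bethe roots have been fully analyzed only for the totally asymmetric process
and its close relatives.
To our knowledge no description of the spectrum of $\mathcal{L}$ has been proved.

Our main result is such a description for every $L>0$.
Consider the entire functions $Q_{+}$ and $Q_{-}$ which tend to $1$ at infinity
in all right and all left half-planes, respectively, and satisfy
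\begin{align}\label{eq:W}
Q_{+}(\xi)Q_{-}(\xi)-Q_{+}(\xi+1)Q_{-}(\xi-1)=\eta\, e^{L\xi^{2}/2}
\end{align}
for some constant $\eta$. Define the number $E$ by the expansion
\begin{align*}
\log\frac{Q_{+}(\xi)}{Q_{+}(\xi+1)}=-\frac{p}{\xi^{2}}-\frac{2E}{\xi^{3}}+O(\xi^{-4})\qquad(\xi\to+\infty).
\end{align*}
Then {\it the spectrum of $\mathcal{L}$ consists exactly of these numbers $E$},
and the multiplicities agree (see Theorem \ref{thm:main} below).
If $\eta\neq0$, each zero $\zeta$ of $Q_{+}$ satisfies
$e^{L(\zeta-1/2)}=-Q_{+}(\zeta+1)/Q_{+}(\zeta-1)$.
For a polynomial of degree $k$ this is the Lieb-Liniger equation with the rapidities $\zeta-1/2$.
Our $Q_{+}$ behaves like $\xi^{0}$, and in this sense it is a Bethe state with zero particles.

For the proof we approximate $\mathcal{L}$ by the weakly asymmetric exclusion process.
Its scattering factor is that of \cite{T} after a shift of the spectral variables,
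and its state space is finite.
The algebraic tools are known.
They are Baxter's $Q$-operator \cite{B} written as a trace over a $q$-boson \cite{BLZ, LP},
the Wronskian form of the Bethe equations \cite{PS},
and the counting of solutions by the degree of a Wronski map as in \cite{MTV}.
Two new estimates allow us to pass to the limit.
The first one shows that the solutions of \eqref{eq:W} are isolated, so that each of them survives the discretization.
The second one shows that the solutions attached to slow modes of the lattice process cannot escape to infinity.
It uses the queues of Martin \cite{M}, which we compare with a discrete form of
the periodic Pitman transform of Corwin, Gu and Sorensen \cite{CGS}.

The theorem turns the construction of eigenvalues into a problem in one complex variable.
We solve it for an infinite family of real eigenvalues,
and we recover the exponent $3/2$ and the constant of Gwa and Spohn for the KPZ equation itself
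(see Proposition \ref{prop:real} below).
We do not prove that the first member of this family is the spectral gap,
and we do not discuss expansions in eigenfunctions.

The plan is the following.
Section \ref{sec:pre} deals with the approximation by the exclusion process.
In Section \ref{sec:def} we rewrite \eqref{eq:W} as a fixed point problem,
and in Section \ref{sec:discrete} we show that its solutions are isolated.
The Baxter operators are constructed in Section \ref{sec:baxter}.
Section \ref{sec:main} contains the main theorem, and Section \ref{sec:real} the application.


\section{Preliminaries}\label{sec:pre}

Fix $L>0$. Constants denoted by $C$ may depend on $L$ and change from line to line.
Let $Z$ be the mild solution of \eqref{eq:she} and $\mathbb{W}$ the law of the standard Brownian bridge on $[0,L]$.
We define $\mathcal{L}$ as the generator of the process $\log Z_{t}-\log Z_{t}(0)$ on the complex space $L^{2}(\mathbb{W})$.

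For a large integer $n$ set $\epsilon:=\sqrt{2L/n}$ and $q:=e^{-\epsilon}$.
Let $X_{n}$ be the set of configurations $\tau\in\{0,1\}^{\mathbb{Z}/2n\mathbb{Z}}$ with $n$ particles,
equipped with the uniform probability measure.
We identify $\tau$ with the set of occupied sites.
Denote by $\mathcal{M}$ the generator of the ASEP on $X_{n}$ with jump rate $1$ to the left and $q$ to the right. Set
\begin{align*}
\mathcal{L}_{n}:=8\epsilon^{-4}\mathcal{M},\qquad
h^{\tau}(x):=\epsilon\sum_{i=1}^{x}(\tfrac12-\tau_{i}).
\end{align*}
We also regard $h^{\tau}$ as a piecewise linear function on $[0,L]$ by placing $x$ at $xL/2n$.
The Dirichlet form is
\begin{align*}
\mathcal{E}(f):=-\Re\langle f,\mathcal{L}_{n}f\rangle
=2(1+q)\epsilon^{-4}\sum_{x}\mathbb{E}|f(\tau^{x,x+1})-f(\tau)|^{2},
\end{align*}
where $\tau^{x,x+1}$ is obtained by exchanging two sites. We use two known results.
\begin{enumerate}
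\item[(F1)] The stationary process $h^{\tau_{t}}$ generated by $\mathcal{L}_{n}$ converges in law,
with the uniform topology in space, to the stationary process generated by $\mathcal{L}$.
This is the theorem of Bertini and Giacomin \cite{BG}. For the ring see \cite{CT}.
\item[(F2)] The symmetric exclusion process on a segment of $l$ sites satisfies the logarithmic Sobolev
inequality, and hence the Poincar\'e inequality, with constant $Cl^{2}$ for any number of particles \cite{LY, Y}.
In particular $\operatorname{Ent}(|f|^{2})\le C\mathcal{E}(f)$.
By \cite[Theorem 3.5]{DS} there is a $t_{0}$ independent of $n$ such that
$e^{t_{0}\mathcal{L}_{n}}$ is a contraction from $L^{2}$ to $L^{4}$.
\end{enumerate}

\begin{lem}\label{lem:approx}
Let $2\le N\le n^{1/4}$ and $x_{i}:=\lfloor 2ni/N\rfloor$.
For any function $f$ on $X_{n}$ with $|f|\le1$ there is a function $\phi$ on $\mathbb{R}^{N}$,
bounded by $2$ and $C\sqrt{N}$-Lipschitz for the $\ell^{1}$-norm, such that
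\begin{align*}
\|f-\phi(h^{\tau}(x_{1}),\ldots,h^{\tau}(x_{N}))\|_{2}\le C(1+\mathcal{E}(f))^{1/2}/N.
\end{align*}
\end{lem}

\begin{proof}
Let $\Pi$ be the conditional expectation given the numbers of particles in the blocks $(x_{i-1},x_{i}]$.
Define $\Pi'$ in the same way for the blocks between their midpoints.
The Poincar\'e inequality gives
\begin{align*}
\|f-\Pi\Pi'f\|_{2}\le\|f-\Pi f\|_{2}+\|f-\Pi'f\|_{2}\le C\mathcal{E}(f)^{1/2}/N.
\end{align*}
The function $\Pi'f$ depends only on the heights at the midpoints.
Given the heights $h^{\tau}(x_{i})$, these are independent and have rescaled hypergeometric laws.
Suppose that the density of a block lies in $[1/4,3/4]$.
If the height at one end changes by $\epsilon$, then the law at the midpoint changes
by at most $C\sqrt{N/n}$ in total variation.
Hence $\Pi\Pi'f$ is a $C\sqrt{N}$-Lipschitz function of the $h^{\tau}(x_{i})$
on the set where all the densities lie in $[1/4,3/4]$.
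By Chebyshev's inequality the complement has probability at most $CN^{2}/n\le C/N^{2}$.
Take a bounded Lipschitz extension as $\phi$.
\end{proof}

\begin{lem}\label{lem:coupling}
Suppose that $\mathcal{L}_{n}f=Ef$ and $\Re E\ge-K$.
Let $\tau,\tau'$ be random configurations, each uniformly distributed, and set
$\Delta:=\max_{x}\mathbb{E}\min(1,|h^{\tau}(x)-h^{\tau'}(x)|)$. Then
\begin{align*}
\mathbb{E}|f(\tau)-f(\tau')|\le C_{K}(\Delta+\epsilon)^{1/5}\|f\|_{1}.
\end{align*}
\end{lem}

\begin{proof}
Let $\|f\|_{2}=1$. Then $\mathcal{E}(f)\le K$ and $\|f\|_{4}\le e^{t_{0}K}$,
so $\|f\|_{1}$ is bounded below by H\"older's inequality.
Truncate $f$ radially at the level $\sqrt{N}$.
This does not increase $\mathcal{E}$ and changes $f$ by at most $C_{K}/\sqrt{N}$ in $L^{2}$.
Apply Lemma \ref{lem:approx} to the truncation divided by $\sqrt{N}$.
We get $\mathbb{E}|f(\tau)-f(\tau')|\le C_{K}(N^{-1/2}+N^{2}\Delta)$.
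Now take $N$ of order $(\Delta+\epsilon)^{-2/5}$.
\end{proof}

\begin{prop}\label{prop:conv}
The operator $\mathcal{L}$ has compact resolvent.
If the boundary of a disc contains no eigenvalue of $\mathcal{L}$, then for large $n$
the operators $\mathcal{L}_{n}$ and $\mathcal{L}$ have the same number of eigenvalues in the disc,
counted with algebraic multiplicity.
\end{prop}

\begin{proof}
Realize the stationary height functions $h_{n}$ and the bridge $h$ on one probability space $\Omega$
so that $h_{n}\to h$ uniformly, almost surely.
Then $L^{2}(X_{n})$ and $\mathcal{H}:=L^{2}(\mathbb{W})$ are subspaces of $L^{2}(\Omega)$.
Extend $G_{n}:=(1-\mathcal{L}_{n})^{-1}$ and $G:=(1-\mathcal{L})^{-1}$ by zero on the orthogonal complements.

Let $\|f_{n}\|\le1$, and let $u_{n}$ be $G_{n}f_{n}$ or $G_{n}^{*}f_{n}$.
Then $\|u_{n}\|\le1$ and $\mathcal{E}(u_{n})\le1$, so $|u_{n}|^{2}$ is uniformly integrable by (F2).
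Truncation, Lemma \ref{lem:approx} and the Arzel\`a-Ascoli theorem show that $\{u_{n}\}$ is precompact
and that its limit points lie in $\mathcal{H}$.
By (F1) we have $\langle f,G_{n}g\rangle\to\langle f,Gg\rangle$ for bounded continuous functions $f,g$ of $h$,
and hence for $f,g\in\mathcal{H}$.
If $f$ or $g$ is orthogonal to $\mathcal{H}$, the limit is zero by the statement on limit points.
Thus $G_{n}\to G$ and $G_{n}^{*}\to G^{*}$ weakly, and by precompactness strongly.
It follows that $G$ is compact, and that $G_{n}f_{n}\to Gf$ in norm whenever $f_{n}\to f$ weakly.
Therefore $\|G_{n}-G\|\to0$, and the spectral projections converge.
\end{proof}


\section{Definition of Bethe pairs}\label{sec:def}

\subsection{Bethe pairs and their energy}

\begin{definition}
A {\it Bethe pair} is a pair $(Q_{+},Q_{-})$ of entire functions which satisfies \eqref{eq:W}
for some $\eta\in\mathbb{C}$, and such that for every real $a$ we have $Q_{\pm}(\xi)\to1$
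as $\xi\to\infty$ in the half-plane $\pm\Re\xi\ge a$.
The pair $(1,1)$ is called {\it trivial}.
\end{definition}

Set $w(\xi):=\eta e^{L\xi^{2}/2}$ and $\Phi(\xi):=Q_{+}(\xi+1)Q_{-}(\xi-1)$.
We say that $R\ge2$ is {\it admissible} if $Q_{\pm}$ has no zero with $|\xi|\ge R$ and $\pm\Re\xi\ge0$,
and if $|w/\Phi|\le e^{-|\Im\xi|}$ for $|\Re\xi|\le1$ and $|\Im\xi|\ge R$.
Every large $R$ is admissible. For $|\xi|\ge R$ define
\begin{align}\label{eq:F}
F(\xi):=\pm\log\frac{Q_{\pm}(\xi)}{Q_{\pm}(\xi\pm1)}\qquad(\pm\Re\xi>0),
\end{align}
with the branches vanishing at infinity.

\begin{lem}\label{lem:energy}
There are constants $p$ and $E$ such that $F(\xi)=-p\xi^{-2}-2E\xi^{-3}+O(\xi^{-4})$ in both half-planes, and
\begin{align}\label{eq:E}
E=-\lim_{R\to\infty}\frac{1}{4\pi i}\oint_{|\xi|=R}\xi^{2}F(\xi)\,d\xi.
\end{align}
If $R$ is admissible and $|\Re F|\le K$ on $|\xi|=2R$, then $|F(\xi)|\le C_{R,K}|\xi|^{-2}$ for $|\xi|\ge3R$.
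\end{lem}

\begin{proof}
By \eqref{eq:W} the jump of $F$ across the imaginary axis is $J:=\log(1+w/\Phi)$. The function
\begin{align*}
F_{1}(\xi):=\frac{1}{2\pi}\int_{|t|>R}\frac{J(it)}{\xi-it}\,dt
\end{align*}
has the same jump.
Moving the contour sideways, we see that $F_{1}$ has an asymptotic expansion in $1/\xi$ on $|\xi|\ge2R$,
with bounds depending only on $R$.
The difference $F-F_{1}$ is holomorphic in $|\xi|>R$ and vanishes at infinity.
Its Laurent coefficients are controlled by its real part on $|\xi|=2R$.
The coefficient of $1/\xi$ in $F$ is zero because $\sum_{j\ge0}F(\xi+j)$ converges to $\log Q_{+}(\xi)$ for large positive $\xi$.
All the assertions follow.
\end{proof}

We call $E$ the {\it energy} of the pair.

\subsection{Fixed point problem}

Set $\alpha:=1/20$. Let $\mathcal{B}$ be the Banach space of functions $\psi:\mathbb{R}\to\mathbb{C}$ with $\psi(0)=0$ and
\begin{align*}
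\|\psi\|:=\sup_{\omega}e^{\omega^{2}/8L}|\psi(\omega)|
+\sup_{\omega\neq\omega'}\frac{|\psi(\omega)-\psi(\omega')|}{|\omega-\omega'|^{\alpha}}<\infty.
\end{align*}
For $\psi\in\mathcal{B}$ we put $\kappa(\omega):=\psi(\omega)/(1-e^{-|\omega|})$ and
\begin{align}\label{eq:Qpsi}
Q_{\pm}(\xi):=1+\int_{\pm\omega>0}e^{-\xi\omega}\kappa(\omega)\,d\omega.
\end{align}
Write $\psi_{\pm},\kappa_{\pm}$ for the restrictions to the half-lines,
and $\gamma$ for the centered Gaussian density of variance $L$.
Then \eqref{eq:W} is the Laplace transform of
\begin{align}\label{eq:int}
\psi+B(\psi)=\eta\gamma,\qquad
B(\psi):=\psi_{+}*\kappa_{-}+\psi_{-}*(\kappa_{+}-\psi_{+}).
\end{align}
The value at $0$ determines $\eta$. Hence \eqref{eq:int} means that $\psi$ is a fixed point of
\begin{align*}
\mathcal{N}(\psi):=\frac{B(\psi)(0)}{\gamma(0)}\gamma-B(\psi).
\end{align*}
For $\sigma\ge0$ we have
$B(\psi)(\pm\sigma)=\int_{0}^{\infty}(1-e^{-2\omega-\sigma})\kappa(\mp\omega)\kappa(\pm(\omega+\sigma))\,d\omega$,
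and therefore
\begin{align}\label{eq:Bbound}
|B(\psi)(\pm\sigma)|\le2\int_{0}^{\infty}|\kappa(\mp\omega)|\,|\psi(\pm(\omega+\sigma))|\,d\omega.
\end{align}

\begin{lem}\label{lem:equiv}
The formula \eqref{eq:Qpsi} gives a bijection from the fixed points of $\mathcal{N}$ in $\mathcal{B}$ to the Bethe pairs.
If $|\eta|\le K$ and
\begin{align}\label{eq:decay}
|Q_{\pm}(\xi)-Q_{\pm}(\xi\pm1)|\le K/(1+|\xi|^{2})\qquad(\pm\Re\xi\ge0),
\end{align}
then $\|\psi\|\le C_{K}$.
\end{lem}

\begin{proof}
A fixed point gives a Bethe pair by the Riemann-Lebesgue lemma.
Conversely, a Bethe pair satisfies \eqref{eq:decay} for some $K$ by Lemma \ref{lem:energy}.
Summation gives $|Q_{\pm}-1|\le CK/(1+|\xi|)$.
By the Paley-Wiener theorem \eqref{eq:Qpsi} holds with $\|\kappa\|_{L^{2}}\le CK$.
The differences in \eqref{eq:decay} are the Laplace transforms of $\psi_{\pm}$.
Hence $\psi_{\pm}$ are $\alpha$-H\"older on $\mathbb{R}$ with constant $CK$, and $\psi(0)=0$.
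By \eqref{eq:W} these differences are also $O(|\xi|^{-2})$ in every vertical strip,
so $S_{A}:=\sup e^{A|\omega|}|\psi|$ is finite for all $A>0$.
{}From \eqref{eq:int} and \eqref{eq:Bbound} we get
\begin{align*}
S_{A}\le CKe^{LA^{2}/2}+CKA^{-1/2}S_{A}.
\end{align*}
Thus $S_{A}\le CKe^{LA^{2}/2}$ for $A\ge C_{K}$, which gives $|\psi(\omega)|\le C_{K}e^{-\omega^{2}/2L}$.
\end{proof}

Next we discretize $\mathcal{N}$.
Keep only the values of $\psi$ at the points $\epsilon j$ with $|j|\le n$,
and replace the integrals in \eqref{eq:Qpsi} and \eqref{eq:int} by Riemann sums of mesh $\epsilon$.
Replace $\gamma$ by $\gamma_{n}(\epsilon j):=\epsilon^{-1}4^{-n}\binom{2n}{n+j}$,
and extend functions from $\epsilon\mathbb{Z}$ to $\mathbb{R}$ by linear interpolation.
This defines maps $B_{n}$ and $\mathcal{N}_{n}$ with finite-dimensional range.
Put $y=q^{\xi}$. The fixed points of $\mathcal{N}_{n}$ correspond to
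the polynomials $Q_{\pm}$ in $y^{\pm1}$, of degree at most $n$ and with constant term $1$, such that
\begin{align}\label{eq:Wn}
Q_{+}(y)Q_{-}(y)-Q_{+}(qy)Q_{-}(y/q)=\eta\,(4y)^{-n}(1+y)^{2n}.
\end{align}

\begin{lem}\label{lem:compact}
The map $\mathcal{N}:\mathcal{B}\to\mathcal{B}$ is holomorphic and compact,
and $\mathcal{N}_{n}\to\mathcal{N}$ uniformly on bounded sets.
\end{lem}

\begin{proof}
Let $\|\psi\|\le1$. Then $|\kappa|\le C|\omega|^{\alpha-1}$ near $0$, and
\begin{align}\label{eq:transl}
\|\kappa_{\pm}(\cdot+t)-\kappa_{\pm}\|_{L^{1}}\le Ct^{\alpha/2}\qquad(t>0).
\end{align}
The same bound holds for $\psi_{\pm}$.
Hence the second differences of $B(\psi)$ with step $t$ are $O(t^{3\alpha/2})$,
so $B(\psi)$ is H\"older continuous of order $3\alpha/2$.
By \eqref{eq:Bbound} we have $|B(\psi)(\sigma)|\le C(1+|\sigma|)^{-\alpha}e^{-\sigma^{2}/8L}$.
The same arguments apply to sums, and give these bounds for $B_{n}(\psi)$ uniformly in $n$.
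They also hold for $\gamma$ and $\gamma_{n}$, because $\binom{2n}{n+j}\le\binom{2n}{n}e^{-j^{2}/2n}$.
The elements of $\mathcal{B}$ obeying the two bounds form a compact set.
Finally $\gamma_{n}\to\gamma$ and $B_{n}(\psi)\to B(\psi)$ in the supremum norm, uniformly in $\psi$.
On that compact set this implies convergence in $\mathcal{B}$.
\end{proof}


\section{Discreteness of Bethe pairs}\label{sec:discrete}

\begin{prop}\label{prop:finite}
For any $\eta_{0}>0$ there are only finitely many Bethe pairs with $|\eta|\le\eta_{0}$.
Only the trivial pair has $\eta=0$.
\end{prop}

We use standard properties of subharmonic functions \cite{R}.
Take a Bethe pair with $|\eta|\le\eta_{0}$. For real $a$ set
\begin{align*}
H(\xi)=H_{a}(\xi):=Q_{+}(a+\xi)\overline{Q_{-}(a-\bar{\xi})},\qquad \xi=x+it.
\end{align*}
This function is entire, and $H=1+O(1/|\xi|)$ for $x\ge0$. By \eqref{eq:W},
\begin{align}\label{eq:delta}
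\delta(t):=|H(it)|-|H(1+it)|\quad\text{satisfies}\quad|\delta(t)|\le Ce^{-Lt^{2}/2}.
\end{align}
In this section the constants $C$ depend on $\eta_{0}$ and on a bound for $|a|$, but not on the pair. Define
\begin{align*}
G(x+it):=\int_{|x|}^{|x|+1}|H(s+it)|\,ds,
\end{align*}
and denote by $\bar{G}(r)$ its mean over the circle $|\xi|=r$.

\begin{lem}\label{lem:G}
For $\xi\in\mathbb{C}$ and $r,r'\ge1$ we have
\begin{align}\label{eq:G}
G(\xi)\le\bar{G}(\max(1,|\xi|))+C,\qquad|\bar{G}(r)-\bar{G}(r')|\le C|\log(r/r')|.
\end{align}
If $\eta=0$, then $H=1$.
If $\bar{G}(1)\to\infty$ along a sequence of pairs, then $|H|/\bar{G}(1)\to1$ locally uniformly in $x>0$.
\end{lem}

\begin{proof}
The function $G$ is subharmonic off the imaginary axis, and $\partial_{x}G=-\delta(t)$ at $x=+0$.
Hence $G+\frac{1}{\pi}\int\log|\xi-it|\,\delta(t)\,dt$ is subharmonic in $\mathbb{C}$.
Since $G$ is bounded, this function has logarithmic growth, and its Riesz mass is $\frac1\pi\int\delta\le C$.
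The Riesz representation and \eqref{eq:delta} give \eqref{eq:G}.
If $\eta=0$, the mass is zero. Then $|H|$ is harmonic in $x>0$ and $H$ is constant.
In the last case $H/\bar{G}(1)$ is a normal family in $x>0$.
By \eqref{eq:G} any limit $\hat{H}$ satisfies $\int_{x}^{x+1}|\hat{H}(s+it)|\,ds=1$ for $x>1$.
Again $\Delta|\hat{H}|=0$, so $\hat{H}$ is a constant of modulus one.
\end{proof}

Set $\ell(t):=\log|H(it)/H(1+it)|$ and $\mathcal{R}_{t}:=[\frac12,6]+i[t-3,t+3]$.
Let $\ell^{\pm}$ be the positive and the negative part of $\ell$.

\begin{lem}\label{lem:lower}
We have $\int\ell^{+}(t)\log(2+|t|)\,dt\le C$.
If $H$ has no zero in $\mathcal{R}_{t}$, then $|H(1+it)|\ge(2+|t|)^{-C}$.
\end{lem}

\begin{proof}
For $K\ge1$ put $\tilde{G}:=G+\bigl||x|-1+it\bigr|^{-K}$.
Sums and integrals of log-subharmonic functions are log-subharmonic.
By \eqref{eq:delta} there is an $R_{K}\ge2$ such that $\partial_{x}\tilde{G}\ge0$ at $x=+0$ for $|t|\ge R_{K}$.
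Hence $\log\tilde{G}$ is subharmonic in $|\xi|>R_{K}$, and it tends to $0$ at infinity.
For $r>R_{K}$ the number $M(r):=\sup_{|\xi|\ge r}\tilde{G}$ is thus at least $1$ and is attained on $|\xi|=r$.
For $r>4R_{K}$, \eqref{eq:G} gives
\begin{align*}
M(r/4)\le M(r)+C\le CM(r),
\end{align*}
where $C$ does not depend on $K$.

Let $\xi_{0}=3+it$ and $r=|\xi_{0}|>4R_{K}$.
The subharmonic function $\log(\tilde{G}/M(r/4))$ is non-positive on $|\xi|>r/4$
and is at least $-C$ at a point of $|\xi|=r$.
By scaling and compactness, its maximum on $|\xi-\xi_{0}|\le r/4$ is at least $-C$.
By the three circles theorem with the radii $1,r/4,r/2$,
its maximum on $|\xi-\xi_{0}|\le1$ is at least $-C_{1}\log r$.
Here $C_{1}$ is independent of $K$, and we choose $K=C_{1}+1$.
Then for $|t|\ge C$ there is a point of $[2,5]+i[t-1,t+1]$ at which $|H|\ge\frac12r^{-C_{1}}M(r/4)$.
On the other hand $|H|\le CM(r/4)$ on $\mathcal{R}_{t}$ by the mean value inequality.

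Therefore there is an $M_{t}\ge1$ such that the superharmonic function $V:=\log(M_{t}/|H|)$
is non-negative on $\mathcal{R}_{t}$ and is at most $C\log(2+|t|)$ at a point of the smaller rectangle.
This extends to $|t|\le C$ by compactness, because by \eqref{eq:G} the same upper bound for $|H|$
holds on a fixed larger rectangle.
Harnack's inequality now gives the second assertion.
The Riesz decomposition gives $\int_{t-1}^{t+1}V(1+is)^{2}ds\le C\log^{2}(2+|t|)$.
The first assertion follows from this and
\begin{align*}
\ell^{+}(s)\le\log\bigl(1+Ce^{V(1+is)-Ls^{2}/2}\bigr)\le C\,\frac{1+V(1+is)^{2}}{1+s^{2}}.
\end{align*}
\end{proof}

\begin{lem}\label{lem:zeros}
The zeros of $H$ in $x\ge0$ satisfy $|\xi|\le C$. Moreover $\bar{G}(1)\le C$.
\end{lem}

\begin{proof}
The function $U(x+it):=\int_{|x|}^{|x|+1}\log|H(s+it)|\,ds$ vanishes at infinity.
Computing its Laplacian we find
\begin{align}\label{eq:U}
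U(\xi)=\int\log|\xi-\zeta|\,d(\nu-\nu')(\zeta),\qquad\nu(\mathbb{C})=\nu'(\mathbb{C}).
\end{align}
Here $\nu'$ is the measure $\ell^{+}dt/\pi$ on the imaginary axis.
The measure $\nu$ is the sum of $\ell^{-}dt/\pi$ and, for each zero $\zeta$ of $H$,
of the length measure on $[\zeta-1,\zeta]\cap\{x>0\}$ and on its mirror image.

Suppose that $H$ has a zero $\zeta$ with $\Re\zeta\ge1$. Then $\nu'(\mathbb{C})\ge2$.
This forces $\bar{G}(1)\le C$, since $\bar{G}(1)\to\infty$ would imply $\nu'(\mathbb{C})\to0$
by \eqref{eq:delta} and Lemmas \ref{lem:G} and \ref{lem:lower}.
Average \eqref{eq:U} over the unit circle and use Jensen's inequality. We obtain
\begin{align*}
\log^{+}(|\zeta|-1)\le\int\log^{+}|\cdot|\,d\nu\le\log\bar{G}(1)+\int\log^{+}|\cdot|\,d\nu'\le C.
\end{align*}
Applying this to $H_{a-1}$ and $H_{a+1}$, we bound the zeros of $Q_{+}$ in $\Re\xi\ge a$
and those of $Q_{-}$ in $\Re\xi\le a$. This is the first assertion.

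Now Lemma \ref{lem:lower} and \eqref{eq:delta} give $|\ell(t)|\le e^{-|t|}$ for $|t|\ge C$.
Since $\nu(\mathbb{C})\le C$, the formula \eqref{eq:U} shows that $U(2)\le C$.
By Lemma \ref{lem:G} this excludes $\bar{G}(1)\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
By Lemmas \ref{lem:lower} and \ref{lem:zeros}, any $R\ge C$ is admissible for all the pairs with $|\eta|\le\eta_{0}$.
By \eqref{eq:G} the functions $H_{a}$ are locally uniformly bounded in $x>0$.
Harnack's inequality then bounds $|\log|H_{a}||$ on compact subsets of $\{x\ge1,\ |\xi|\ge C\}$. The identity
\begin{align}\label{eq:ratio}
\frac{Q_{+}(\xi)}{Q_{+}(\xi+1)}=\frac{H_{-1}(\xi+1)}{H_{-1/2}(\xi+3/2)}
\end{align}
and its mirror image bound $\Re F$ on $|\xi|=2R$.
By Lemma \ref{lem:energy} there is a uniform $R'$ such that \eqref{eq:decay} and $|Q_{\pm}-1|\le1/2$
hold for $|\xi|\ge R'$ in the respective half-planes.
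For $|\xi|\le R'+1$ and $\Re\xi\ge0$ we have $|Q_{+}(\xi)|\le2|H_{-R'}(\xi+R')|\le C$, and similarly for $Q_{-}$.
Hence \eqref{eq:decay} holds with a uniform $K$.
By Lemmas \ref{lem:equiv} and \ref{lem:compact}, the fixed points with $|\eta|\le\eta_{0}$ form a compact subset of $\mathcal{B}$.
If $\eta=0$, then \eqref{eq:ratio} and Lemma \ref{lem:G} show that $Q_{\pm}$ are periodic, and so equal to $1$.

Since $1-\mathcal{N}'(\psi)$ is a Fredholm operator, the set of fixed points is locally a finite-dimensional analytic set.
The point $0$ is isolated because $\mathcal{N}$ is quadratic.
On any other connected component the holomorphic function $1/\eta$ attains its maximum modulus, by the compactness just proved.
Hence $\eta$ is constant there, and the component is compact.
Then every continuous linear functional is constant on it, so it is a point.
Thus all the fixed points are isolated, and the proposition follows.
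\end{proof}

We define the {\it multiplicity} of a Bethe pair as the Leray-Schauder index of the corresponding fixed point of $\mathcal{N}$.
For an isolated fixed point of a compact holomorphic map this index is a positive integer,
and in finite dimension it is the usual multiplicity of a solution \cite{S}.


\section{Baxter operators}\label{sec:baxter}

\subsection{Transfer matrix and Wronskian relation}

We introduce a twist $z$ with $|z|\le1$ and parameters $\theta_{1},\ldots,\theta_{2n}\in\mathbb{C}^{\times}$.
Set $b(y):=\prod_{x}(1+\theta_{x}y)$ and
\begin{align*}
&\mathsf{R}_{00}(y):=\begin{pmatrix}1+y&0\\0&1+qy\end{pmatrix},&
&\mathsf{R}_{01}(y):=\begin{pmatrix}0&0\\(1-q)y&0\end{pmatrix},\\
&\mathsf{R}_{10}(y):=\begin{pmatrix}0&q-1\\0&0\end{pmatrix},&
&\mathsf{R}_{11}(y):=\begin{pmatrix}1+qy&0\\0&q(1+y)\end{pmatrix}.
\end{align*}
The transfer matrix of the six-vertex model is the matrix on $X_{n}$ with the entries
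\begin{align*}
\mathbf{T}(y)(\tau,\tau'):=\tr\Bigl(\operatorname{diag}(1,z)\prod_{x=1}^{2n}\mathsf{R}_{\tau_{x}\tau'_{x}}(\theta_{x}y)\Bigr).
\end{align*}
By the Yang-Baxter equation \cite{B} its coefficients generate a commutative algebra $\mathcal{A}$.
The constant term is the scalar $1+zq^{n}$, and the leading coefficient is the scalar $q^{n}(1+zq^{n})\prod_{x}\theta_{x}$.

Let $z=\theta_{x}=1$ for a moment, and put $c:=(1+y)/(1+qy)$.
After division by $1+qy$, the non-zero weights above are $c,1$; $c-1$; $qc-1$; and $1,qc$.
Expansion in $c$ gives
\begin{align}\label{eq:TM}
(1+qy)^{-2n}\mathbf{T}(y)=\mathsf{U}(1+c\mathcal{M}+O(c^{2})),
\end{align}
where $\mathsf{U}$ is the rotation by one site. In particular $\mathcal{M}\in\mathcal{A}$ in this case.

The $q$-boson operators act on functions of $g\in\mathbb{Z}_{\ge0}$ by
$(\mathsf{a}^{+}f)(g):=f(g+1)$ and $(\mathsf{a}^{-}f)(g):=(1-q^{g})f(g-1)$. Set
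\begin{align*}
\mathsf{L}_{00}(y):=1+yq^{g},\quad\mathsf{L}_{01}(y):=\mathsf{a}^{-},\quad
\mathsf{L}_{10}(y):=\mathsf{a}^{+},\quad\mathsf{L}_{11}(y):=1.
\end{align*}

\begin{definition}
For $|z|<1$ the {\it Baxter operator} $\mathbf{P}(y)=\sum_{j=0}^{n}\mathbf{P}_{j}y^{j}$ is defined by
\begin{align*}
\mathbf{P}(y)(\tau,\tau'):=\prod_{x}\theta_{x}^{\tau'_{x}-1}\,
\tr\Bigl(z^{g}\prod_{x=1}^{2n}\mathsf{L}_{\tau_{x}\tau'_{x}}(\theta_{x}y)\Bigr).
\end{align*}
\end{definition}

Its leading coefficient is the scalar $\mathbf{P}_{n}=1/(1-zq^{n})$.

\begin{lem}
It holds that
\begin{align}\label{eq:TQ}
\mathbf{T}(y)\mathbf{P}(qy)=b(qy)\mathbf{P}(y)+zq^{n}b(y)\mathbf{P}(q^{2}y).
\end{align}
\end{lem}

\begin{proof}
Put $\mathsf{X}_{ik}:=\sum_{j}\mathsf{R}_{ij}(y)\otimes\mathsf{L}_{jk}(qy)$.
Consider the row $u=(1,-\mathsf{a}^{-})$ and the column $v=(\mathsf{a}^{-},1)^{t}$.
Using $\mathsf{a}^{-}\mathsf{a}^{+}=1-q^{g}$, $\mathsf{a}^{+}\mathsf{a}^{-}=1-q^{g+1}$ and
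$q^{g}\mathsf{a}^{-}=\mathsf{a}^{-}q^{g+1}$, one checks in each of the four cases that
\begin{align*}
u\mathsf{X}_{ik}=(1+qy)\mathsf{L}_{ik}(y)u,\qquad
\mathsf{X}_{ik}v=q^{i}(1+y)\,v\,\mathsf{L}_{ik}(q^{2}y).
\end{align*}
The twist $\mathsf{Z}=\operatorname{diag}(z^{g},z^{g+1})$ satisfies $u\mathsf{Z}=z^{g}u$ and $\mathsf{Z}v=vz^{g+1}$.
Hence conjugation by $\left(\begin{smallmatrix}1&\mathsf{a}^{-}\\0&1\end{smallmatrix}\right)$
makes all these matrices triangular. Taking the trace we get \eqref{eq:TQ}.
\end{proof}

Let us read \eqref{eq:TQ} as a recursion for the coefficients.
Starting from the top, $\mathbf{P}_{j}$ appears with a non-zero multiple of $(q^{j}-q^{n})(1-zq^{j})$.
Hence $\mathbf{P}_{j}\in\mathcal{A}$, and for $j\ge1$ this remains true at $z=1$.
Starting from the bottom, the factor is $(1-q^{j})(1-zq^{n+j})$.
Hence \eqref{eq:TQ} has a unique power series solution $\mathbf{Q}_{+}(y)=\sum_{j}\mathbf{Q}_{+,j}y^{j}$ with constant term $1$.
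Its coefficients lie in $\mathcal{A}$ and are continuous for $|z|\le1$.
For $|z|<1$ we have $\mathbf{P}(y)=\mathbf{Q}_{+}(y)\mathbf{P}_{0}$.
Since $\mathbf{P}_{n}$ is invertible, so is $\mathbf{P}_{0}$. Thus $\mathbf{Q}_{+}$ is a polynomial of degree at most $n$, and
\begin{align}\label{eq:QP}
\mathbf{Q}_{+,j}=(1-zq^{n})\mathbf{Q}_{+,n}\mathbf{P}_{j}\qquad(1\le j\le n).
\end{align}
By continuity both facts hold at $z=1$.

Define $(\mathsf{J}\tau)_{x}:=1-\tau_{2n+1-x}$ and $\theta^{*}_{x}:=1/\theta_{2n+1-x}$.
The identity $\mathsf{R}_{ij}(1/qy)=(-1)^{i-j}q^{i-1}y^{-1}\mathsf{R}_{1-i,1-j}(y)^{t}$ implies that
\begin{align*}
\mathbf{T}(y;\theta)=q^{n}y^{2n}\prod_{x}\theta_{x}\cdot\mathsf{J}\mathbf{T}(1/qy;\theta^{*})\mathsf{J}.
\end{align*}
Therefore $\mathbf{Q}_{-}(y):=\mathsf{J}\mathbf{Q}_{+}(1/y;\theta^{*})\mathsf{J}$ has coefficients in $\mathcal{A}$ and satisfies
\begin{align*}
\mathbf{T}(y)\mathbf{Q}_{-}(y)=q^{n}b(y)\mathbf{Q}_{-}(qy)+zb(qy)\mathbf{Q}_{-}(y/q).
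\end{align*}
Let $Q_{\pm}$ be the eigenvalues of $\mathbf{Q}_{\pm}$ on a joint eigenvector of $\mathcal{A}$.
They determine the eigenvalue of $\mathbf{T}$, and we call $(Q_{+},Q_{-})$ a {\it joint eigenvalue}.
Its multiplicity is the dimension of the generalized eigenspace.
Set $W(y):=Q_{+}(y)Q_{-}(y)-zQ_{+}(qy)Q_{-}(y/q)$.
Eliminating $\mathbf{T}$ we get $b(qy)W(y)=q^{n}b(y)W(qy)$.
So the rational function $y^{n}W/b$ is invariant under $y\mapsto qy$, and
\begin{align}\label{eq:Wz}
Q_{+}(y)Q_{-}(y)-zQ_{+}(qy)Q_{-}(y/q)=\eta\,(4y)^{-n}b(y)
\end{align}
for a constant $\eta$.

\begin{prop}\label{prop:lattice}
Let $z=\theta_{x}=1$. Every joint eigenvalue solves \eqref{eq:Wn}.
Every isolated solution of \eqref{eq:Wn} is a joint eigenvalue, with the same multiplicity.
\end{prop}

\begin{proof}
The first assertion is \eqref{eq:Wz}.
Let $|z|<1$ and $\theta$ be arbitrary.
In a solution of \eqref{eq:Wz} the lowest term of the left hand side does not cancel.
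Hence $\eta\neq0$ and $Q_{\pm}$ have degree $n$.
Let $A$ be the monic multiple of $Q_{+}$ and $A':=y^{n}Q_{-}$.
Then the solutions form the fiber over $b/\prod_{x}\theta_{x}$ of the map
\begin{align*}
(A,A')\mapsto\frac{A(y)A'(y)-zq^{n}A(qy)A'(y/q)}{1-zq^{n}}
\end{align*}
from pairs of monic polynomials of degree $n$ to monic polynomials of degree $2n$.
This map is weighted homogeneous, with the weights $1,\ldots,n,1,\ldots,n$ on the source and $1,\ldots,2n$ on the target.
Comparison of the lowest terms shows that the fiber over $y^{2n}$ is the single point $(y^{n},y^{n})$.
Hence the map is finite of degree $\binom{2n}{n}=|X_{n}|$.

At $z=0$ the matrix $\mathbf{T}(y)$ is triangular for the order of the height functions.
Its diagonal entries are $\prod_{x}(1+q^{\tau_{x}}\theta_{x}y)$.
Hence for generic $(z,\theta)$ there are $|X_{n}|$ distinct joint eigenvalues, and they exhaust the fiber.
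By continuity, the joint eigenvalues and the solutions coincide with multiplicities for all $\theta$ and $|z|<1$.
Finally let $z\to1$. An isolated solution of multiplicity $d$ is the limit of exactly $d$ solutions,
and the joint eigenvalues are continuous at $z=1$.
\end{proof}

\subsection{Queues}

{}From now on $z=\theta_{x}=1$.
Take $\tau\in X_{n}$ and a set $S$ of $n+j$ sites, where $j\ge1$.
Set $\mathsf{s}:=q^{g}+\mathsf{a}^{-}$.
Let $\mathsf{Y}_{x}$ be $\mathsf{a}^{+}$ for $x\in\tau\setminus S$, $\mathsf{s}$ for $x\in S\setminus\tau$, and $1$ otherwise.
These matrices describe the arrivals and the services of a queue of length $g$, as in \cite{M}. We have
\begin{align}\label{eq:trace}
\tr(\mathsf{Y}_{1}\cdots\mathsf{Y}_{2n})=1/(1-q^{j}).
\end{align}
Indeed, the diagonal entries are $O(q^{jg})$, and the formula is clear for the word $\mathsf{s}^{j}$.
In general use $\mathsf{a}^{+}\mathsf{s}=q\mathsf{s}\mathsf{a}^{+}+1-q$, the cyclicity of the trace and induction on the length of the word.
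They show that the error in \eqref{eq:trace} for any word is $q$ times the error for another word of the same length.
So all the errors vanish.

Define a Markov matrix $\mathsf{K}_{j}$ on $X_{n}$ as follows.
Given $\tau$, choose $S$ uniformly.
Then choose a closed path $(g_{x})$ with probability $(1-q^{j})\prod_{x}\mathsf{Y}_{x}(g_{x-1},g_{x})$,
and put $\tau'_{x}:=\tau_{x}-g_{x}+g_{x-1}$.
Note that $\tau'\subset S$ and
\begin{align}\label{eq:height}
h^{\tau'}(x)-h^{\tau}(x)=\epsilon(g_{x}-g_{0}).
\end{align}
Expanding the definition of $\mathbf{P}$ we find $(1-q^{j})\mathbf{P}_{j}=\binom{2n}{n+j}\mathsf{K}_{j}$.
Hence $\mathsf{K}_{j}$ and $\mathsf{K}_{-j}:=\mathsf{J}\mathsf{K}_{j}\mathsf{J}$ belong to $\mathcal{A}$.
They commute with $\mathcal{M}$, so they preserve the uniform measure.

Let $m_{j}$ be the eigenvalue of $\mathsf{K}_{j}$ on a joint eigenvector, and put $m_{0}:=0$.
Let $\psi$ be the corresponding fixed point of $\mathcal{N}_{n}$.
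{}From \eqref{eq:QP} and the two extreme coefficients of \eqref{eq:Wn} we obtain
\begin{align}\label{eq:psim}
\psi(\epsilon j)=\eta\,\gamma_{n}(\epsilon j)\,m_{j},\qquad|m_{j}|\le1\qquad(|j|\le n).
\end{align}

The path $(g_{x})$ is almost determined by $\tau$ and $S$. To state this, set
\begin{align*}
d(x',x):=|S\cap(x',x]|-|\tau\cap(x',x]|,\qquad
V_{x}(S):=\sum_{x'\in S\setminus\tau}q^{d(x',x)},
\end{align*}
where $x'$ is represented in $(x-2n,x]$.

\begin{lem}\label{lem:queue}
{\rm (i)} Fix $\tau$ and $S$ with $j\ge3$.
The mean of $u_{x}:=q^{-g_{x}}$ is $\bar{u}_{x}=\frac{1-q}{1-q^{j-1}}V_{x}(S)$,
and the variance of $u_{x}/\bar{u}_{x}$ is at most $C(\epsilon+1/j)$.

\noindent{\rm (ii)} If $S\subset S'$ and $|S'|=n+j'$, then $q^{j'-j}\le V_{x}(S')/V_{x}(S)\le j'/j$.
\end{lem}

\begin{proof}
(i) Put $\rho_{j}:=(1-q^{j})/(1-q^{j-1})$ and let $r=1,2$.
With $u=q^{-g}$ we have $\mathsf{s}u^{r}=q^{r}u^{r}\mathsf{s}+(1-q^{r})u^{r-1}$.
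Hence for $x\in S\setminus\tau$,
\begin{align*}
\mathbb{E}_{S}u_{x}^{r}=q^{r}\mathbb{E}_{S}u_{x-1}^{r}+(1-q^{r})\rho_{j}\,\mathbb{E}_{S\setminus\{x\}}u_{x}^{r-1}.
\end{align*}
For $x\in\tau\setminus S$ we have $u_{x}=u_{x-1}/q$, and at the other sites $u_{x}=u_{x-1}$.
For $r=1$ the unique periodic solution of this recursion is the stated $\bar{u}_{x}$.
For $x\in S\setminus\tau$ we have $V_{x}(S\setminus\{x\})\le V_{x-1}(S)$, and therefore
\begin{align*}
\mathbb{E}_{S}u_{x}^{2}&\le q^{2}\mathbb{E}_{S}u_{x-1}^{2}+(1-q^{2})\rho_{j}\rho_{j-1}\bar{u}_{x-1},\\
\bar{u}_{x}^{2}&\ge q^{2}\bar{u}_{x-1}^{2}+2q(1-q)\rho_{j}\bar{u}_{x-1}.
\end{align*}
Iterate once around the ring. Since $q^{2j}<1$, we get
$\mathbb{E}_{S}u_{x}^{2}\le\frac{1+q}{2q}\rho_{j-1}\bar{u}_{x}^{2}$.
It remains to note that $\rho_{j-1}\le1+1/(j-2)$.

(ii) When $S$ is replaced by $S'$, each $d(x',x)$ increases by a number in $[0,j'-j]$. This gives the lower bound.
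Telescoping the differences of $q^{d(\cdot,x)}$ we find
\begin{align*}
V_{x}(S)=\frac{1-q^{j}}{1-q}+q^{-1}\sum_{x'\in\tau\setminus S}q^{d(x',x)}.
\end{align*}
The last sum does not increase with $S$. Hence the ratio is at most $(1-q^{j'})/(1-q^{j})\le j'/j$.
\end{proof}


\section{Spectrum of the generator}\label{sec:main}

\begin{thm}\label{thm:main}
For every $L>0$, the spectrum of $\mathcal{L}$ is the set of the energies of the Bethe pairs.
The algebraic multiplicity of an eigenvalue $E$ is the sum of the multiplicities of the pairs with energy $E$.
Each half-plane $\Re E>-K$ contains only finitely many eigenvalues.
If no eigenvalue lies on its boundary, then the eigenvalues of $\mathcal{L}_{n}$ in this half-plane
converge to those of $\mathcal{L}$, with multiplicities.
\end{thm}

In particular the spectral gap of $\mathcal{L}$ is the minimum of $-\Re E$ over the non-trivial Bethe pairs,
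and it is the limit of the gap of $\mathcal{L}_{n}$.
The proof rests on the next lemma.

\begin{lem}\label{lem:main}
Consider the joint eigenvectors on which the eigenvalue of $\mathcal{L}_{n}$ has real part at least $-K$.
The corresponding fixed points of $\mathcal{N}_{n}$ are bounded in $\mathcal{B}$, uniformly in $n$.
\end{lem}

\begin{proof}
The trivial solution of \eqref{eq:Wn} is isolated. By \eqref{eq:TM} and \eqref{eq:TQ}
it gives the simple eigenvalue $0$ of $\mathcal{M}$, so it belongs to the constant function.
Let $f$ be any other joint eigenvector as in the statement. Then $\mathbb{E}f=0$.
We estimate $m_{j}$ for $j>0$ by Lemma \ref{lem:coupling}.
For $j<0$ the same argument applies to $\mathsf{J}f$.
Let $\tau$ be uniform, and construct $S$ and $\tau'$ as in the definition of $\mathsf{K}_{j}$.

First let $\tau''$ be a uniform subset of $S$ with $n$ elements.
It is uniform on $X_{n}$ and independent of $\tau$, and $|h^{\tau'}-h^{\tau''}|\le\epsilon j$.
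Since $m_{j}f(\tau)=\mathbb{E}[f(\tau')-f(\tau'')\,|\,\tau]$, we get
\begin{align}\label{eq:m1}
|m_{j}|\le C_{K}(\epsilon j)^{1/5}.
\end{align}
Next let $3\le j<j'$, and construct $\tau''$ from $\tau$ by $\mathsf{K}_{j'}$ with a set $S'\supset S$.
{}From \eqref{eq:height} and Lemma \ref{lem:queue} we get
\begin{align}\label{eq:m2}
|m_{j}-m_{j'}|\le C_{K}\Bigl(\epsilon(j'-j)+\frac{j'-j}{j}+(\epsilon+1/j)^{1/2}\Bigr)^{1/5}.
\end{align}
Put $s:=\epsilon(j'-j)$ and suppose that $s\le1/9$.
Use \eqref{eq:m1} if $\epsilon j\le\sqrt{s}$ and \eqref{eq:m2} otherwise.
It follows that $|m_{j}-m_{j'}|\le C_{K}(\epsilon|j-j'|)^{\alpha}$ for all $j$ and $j'$.
By \eqref{eq:psim} it now suffices to bound $\eta$.

Suppose that $\eta\to\infty$ along a sequence with $n\to\infty$.
Passing to a subsequence, we may assume that $m_{\lfloor\omega/\epsilon\rfloor}$ converges
locally uniformly to a function $m(\omega)$.
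Divide the equation $\psi+B_{n}(\psi)=\eta\gamma_{n}$ by $\eta^{2}$. In the limit we get $B(\gamma m)=0$.
This means that
\begin{align}\label{eq:degenerate}
A_{+}(\xi)A_{-}(\xi)=A_{+}(\xi+1)A_{-}(\xi-1),\quad
A_{\pm}(\xi):=\int_{\pm\omega>0}\frac{e^{-\xi\omega}\gamma(\omega)m(\omega)}{1-e^{-|\omega|}}\,d\omega.
\end{align}

We claim that $m(\omega)\to1$ as $\omega\to\pm\infty$.
If $\tau$ and $S$ are uniform, the law of $V_{x}(S)$ does not depend on $x$.
Let $\epsilon j\to\omega>0$.
By the invariance principle for sampling without replacement, $\epsilon^{2}V_{x}(S)$ converges in law to
\begin{align*}
\int_{0}^{L}e^{-\omega t/L-\sqrt{2}\beta(t)}\,dt,
\end{align*}
where $\beta$ is a Brownian bridge.
Multiplied by $\omega/L$, this integral tends to $1$ as $\omega\to\infty$.
By \eqref{eq:height} and Lemma \ref{lem:queue} (i), the quantity $\Delta$ of the pair $(\tau,\tau')$
tends to $0$ as $n\to\infty$ and then $\omega\to\infty$. Lemma \ref{lem:coupling} proves the claim.

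The claim implies that $A_{-}(\xi)\sim e^{L\xi^{2}/2}$ as $\xi\to+\infty$.
By \eqref{eq:degenerate} we have $|A_{+}(\xi+1)|\ge2|A_{+}(\xi)|$ for large real $\xi$.
Since $A_{+}$ is bounded on $[0,\infty)$, it vanishes identically. This contradicts the claim.
\end{proof}

\begin{lem}\label{lem:limit}
Let $\psi_{n}$ be the fixed point of $\mathcal{N}_{n}$ attached to a joint eigenvector,
and $E_{n}$ the eigenvalue of $\mathcal{L}_{n}$ on it.
If $\psi_{n}\to\psi$ in $\mathcal{B}$, then $E_{n}$ converges to the energy of the Bethe pair of $\psi$.
\end{lem}

\begin{proof}
Regard the polynomials $Q^{n}_{\pm}$ of $\psi_{n}$ as functions of $\xi$
on the cylinder $\mathbb{C}/(2\pi i/\epsilon)\mathbb{Z}$, with $|\Im\xi|\le\pi/\epsilon$.
They converge to $Q_{\pm}$ locally uniformly.
By \eqref{eq:transl} for sums, there is an $R_{0}$ independent of $n$ such that
$|Q^{n}_{\pm}-1|\le1/4$ for $|\xi|\ge R_{0}$ and $\pm\Re\xi\ge0$.
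Define $F_{n}$ there by \eqref{eq:F}.
The point $y=-1$ is $\xi=i\pi/\epsilon$, and \eqref{eq:TM} and \eqref{eq:TQ} give
\begin{align*}
E_{n}=\frac{1-q}{\epsilon}\cdot8\epsilon^{-4}F_{n}'(i\pi/\epsilon).
\end{align*}
By \eqref{eq:Wn} the jump of $F_{n}$ at $\xi=it$ is $O(\cos^{2n}(\epsilon t/2))$.
It vanishes to order $2n$ at $i\pi/\epsilon$.
Put $\Theta(\xi):=\frac{2}{\epsilon}\tanh\frac{\epsilon\xi}{2}$.
Then $\Theta^{2}F_{n}$ vanishes at both ends of the cylinder,
and its residue at $i\pi/\epsilon$ is $16\epsilon^{-4}F_{n}'(i\pi/\epsilon)$.
For $R\ge R_{0}$, Cauchy's theorem gives
\begin{align*}
\Bigl|8\epsilon^{-4}F_{n}'(i\pi/\epsilon)+\frac{1}{4\pi i}\oint_{|\xi|=R}\Theta^{2}F_{n}\,d\xi\Bigr|
\le C\int_{R}^{\infty}t^{2}e^{-Lt^{2}/4}\,dt.
\end{align*}
Let $n\to\infty$ and then $R\to\infty$, and use \eqref{eq:E}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are at most countably many Bethe pairs. Take $K>0$ such that no energy has real part $-K$.
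Let $\mathcal{U}\subset\mathcal{B}$ be an open ball which contains the fixed points of Lemma \ref{lem:main}
and has no fixed point of $\mathcal{N}$ on its boundary.
By Proposition \ref{prop:finite} it contains finitely many fixed points of $\mathcal{N}$.

Lemma \ref{lem:compact} shows that, for large $n$, the fixed points of $\mathcal{N}_{n}$ in $\overline{\mathcal{U}}$
lie in arbitrarily small neighborhoods of these points.
They form a compact analytic set, which is therefore finite.
By the stability of the Leray-Schauder degree, a Bethe pair of multiplicity $d$ is the limit of exactly $d$ of them,
counted with multiplicity.
By Proposition \ref{prop:lattice} they are joint eigenvalues with the same multiplicities.

Now Lemmas \ref{lem:main} and \ref{lem:limit} show that the eigenvalues of $\mathcal{L}_{n}$ in $\Re E>-K$
converge, with multiplicities, to the energies in this half-plane of the pairs in $\mathcal{U}$.
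This limit does not depend on $\mathcal{U}$, and $\mathcal{U}$ can be taken arbitrarily large.
Hence $\mathcal{U}$ contains all the pairs with $\Re E>-K$.
By Proposition \ref{prop:conv} the limit is the spectrum of $\mathcal{L}$ in $\Re E>-K$.
Since $K$ can be taken arbitrarily large, the theorem follows.
\end{proof}


\section{Real Bethe pairs}\label{sec:real}

In this section we construct the eigenvalues announced in the introduction.
For $U>0$ put $\ell_{U}(s):=\log(1+e^{(\pi^{2}/U^{2}-U^{2}-s^{2})/2})$.
It is decreasing in $U$, so the equation $4\pi U=\int_{\mathbb{R}}\ell_{U}$ has a unique solution. With this $U$ we set
\begin{align*}
E_{*}:=\frac{U^{3}}{3}-\frac{\pi^{2}}{U}+\frac{1}{4\pi}\int_{\mathbb{R}}s^{2}\ell_{U}(s)\,ds.
\end{align*}
Numerically $U\approx1.095$ and $E_{*}\approx-6.51$, in agreement with the constant $6.509\ldots$ of \cite{GS}.

\begin{prop}\label{prop:real}
For every $L>0$ and every odd $r\ge1$, the operator $\mathcal{L}$ has a negative eigenvalue $E_{r}(L)$ such that
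\begin{align*}
E_{r}(L)&=-2\pi^{2}r^{2}/L^{2}+O(1)&&(r\to\infty,\ L\text{ fixed}),\\
E_{1}(L)&=(E_{*}+o(1))L^{-3/2}&&(L\to\infty).
\end{align*}
\end{prop}

\begin{proof}
Take $\zeta=u+iv$ with $0<u\le1/2$ and $v>0$, and a probability measure $\sigma$ on $\mathbb{R}$ with Gaussian tails.
Let $\Psi:=\Gamma'/\Gamma$. For $\Re\xi>0$ set
\begin{align*}
D(\xi):=2u\int\Psi(\xi-it)\,d\sigma(t),\qquad
Q_{+}(\xi):=\frac{\Gamma(\xi+\bar{\zeta})}{\Gamma(\xi-\zeta)}e^{-D(\xi)},
\end{align*}
and put $Q_{-}(\xi):=\overline{Q_{+}(-\bar{\xi})}$.
Then $\Phi(it)=|Q_{+}(1+it)|^{2}>0$.
There is a unique $\eta>0$ for which $\ell(t):=\log(1+w(it)/\Phi(it))$ has integral $4\pi u$. Suppose that
\begin{align}\label{eq:fix}
d\sigma=\frac{\ell(t)\,dt}{4\pi u},\qquad w(\zeta)+\Phi(\zeta)=0.
\end{align}
Then we have
\begin{align*}
\frac{Q_{+}(\xi)}{Q_{+}(\xi+1)}=\frac{\xi-\zeta}{\xi+\bar{\zeta}}
\exp\Bigl(\frac{1}{2\pi}\int\frac{\ell(t)\,dt}{\xi-it}\Bigr).
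\end{align*}
Hence $Q_{+}$ is continuous up to the imaginary axis and \eqref{eq:W} holds there.
By Stirling's formula $Q_{+}\to1$ in $\Re\xi\ge0$.
We continue $Q_{+}$ to the left, strip by strip, by $Q_{+}=(w+\Phi)/Q_{-}$.
The only zero of $Q_{-}$ in $\Re\xi\le0$ is $-\bar{\zeta}$, and the numerator vanishes there by \eqref{eq:fix}.
Thus we obtain a non-trivial Bethe pair, with the real energy
\begin{align}\label{eq:Er}
E=\frac{u^{3}}{3}-uv^{2}+\frac{1}{4\pi}\int t^{2}\ell(t)\,dt.
\end{align}

Let us solve \eqref{eq:fix}. We have
\begin{align*}
\Phi(\zeta)=\frac{\Gamma(1+2u)}{\Gamma(1-2u)}\exp\bigl(-D(1+\zeta)-\overline{D(1-\bar{\zeta})}\bigr).
\end{align*}
Its argument $\vartheta:=\Im(D(1-\bar{\zeta})-D(1+\zeta))$ satisfies
$|\vartheta|\le2u(\Psi(\frac32)-\Psi(\frac12))=4u\le2$.
The second equation in \eqref{eq:fix} holds if $Luv=\pi r+\vartheta$ and $|w(\zeta)|=|\Phi(\zeta)|$.
Put $e^{a}:=\eta/\Phi(0)$. Since $\Psi'$ is bounded on $\Re\xi\ge1/2$, we have
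\begin{align}
\ell(t)&=\log\bigl(1+e^{a-Lt^{2}/2+O(u|t|)}\bigr),\label{eq:ell}\\
|\Phi(\zeta)/w(\zeta)|&=(1-2u)\,e^{-a+L(v^{2}-u^{2})/2+O(u+uv)},\label{eq:mod}
\end{align}
with absolute constants.
{}From \eqref{eq:ell} and $\int\ell=4\pi u\le2\pi$ we get $a\le C$ and $\ell/4\pi u\le C_{0}e^{-Lt^{2}/4}$,
where the constants depend only on $L$.
Let $\Sigma$ be the set of probability measures with density at most $C_{0}e^{-Lt^{2}/4}$.
It is convex and weakly compact.
Use $\beta=Luv$ as a variable in place of $v$, and consider the continuous map
\begin{align*}
(\sigma,u,\beta)\mapsto\Bigl(\frac{\ell\,dt}{4\pi u},\ \bigl[u+|\Phi(\zeta)|-|w(\zeta)|\bigr],\ \pi r+\vartheta\Bigr)
\end{align*}
of $\Sigma\times[u_{0},\frac12]\times[\pi r-2,\pi r+2]$ to itself.
Here the bracket denotes the nearest point of $[u_{0},\frac12]$.
By Schauder's theorem this map has a fixed point.
By \eqref{eq:mod} we have $|\Phi(\zeta)|<|w(\zeta)|$ at $u=1/2$,
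and the opposite inequality at $u=u_{0}$ if $u_{0}$ is small.
Hence the fixed point solves \eqref{eq:fix}.
By Theorem \ref{thm:main} the number \eqref{eq:Er} is an eigenvalue, and we call it $E_{r}(L)$.
It is negative because, by (F2), the non-zero eigenvalues of $\mathcal{L}_{n}$ have real part at most $-1/C$.

Let $r\to\infty$. Then $v\to\infty$, and \eqref{eq:mod} gives $1-2u=O(e^{-Lv^{2}/4})$.
Moreover $\vartheta=O(1/v)$, so $v=2\pi r/L+O(1/r)$. The first formula follows from \eqref{eq:Er}.

Let $r=1$ and $L\to\infty$. Put $U=u\sqrt{L}$ and $V=v\sqrt{L}$, so that $|UV-\pi|\le4u$.
By \eqref{eq:ell},
\begin{align*}
4\pi U=\int\log\bigl(1+e^{a-s^{2}/2+O(|s|/\sqrt{L})}\bigr)\,ds.
\end{align*}
If $U\to\infty$, then $a\to\infty$ and $V\to0$.
If $U\to0$, then $a\to-\infty$ and $V\to\infty$.
Both are impossible because \eqref{eq:mod} is equal to $1$.
Hence $u\to0$, $UV\to\pi$ and $a-(V^{2}-U^{2})/2\to0$.
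Therefore $U$ converges to the solution of $4\pi U=\int\ell_{U}$, and \eqref{eq:Er} gives the second formula.
\end{proof}


\end{document}
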